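\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rips}{\mathcal{VR}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hgt}{ht}

\title[Asymptotically CAT(0) metrics for coarse median groups]{Asymptotically CAT(0) metrics \& Vietoris--Rips complexes for coarse median groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every coarse median group of finite rank, and so every hierarchically hyperbolic group, has a left-invariant metric that is bi-Lipschitz to a word metric and has only CAT(0) asymptotic cones. Equivariant Morse theory then identifies the Vietoris--Rips complexes of this metric as finite universal spaces for proper actions.
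\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Following Kar~\cite{Kar}, a metric space is \emph{asymptotically CAT(0)} if each of its asymptotic cones is CAT(0). Here an asymptotic cone of $(X,d)$ is an ultralimit of the spaces $(X,d/R_i)$, with $R_i\to\infty$ and with arbitrary base points. Hyperbolic spaces and CAT(0) spaces have this property. It is not preserved by quasi-isometries, as the $\ell^1$ and $\ell^2$ metrics on $\mathbb{Z}^2$ show. For a finitely generated group, the question is therefore whether \emph{some} left-invariant metric quasi-isometric to a word metric is asymptotically CAT(0).

This question is especially natural for the coarse median groups of Bowditch~\cite{Bo13}, whose definition we recall below. Those of finite rank include hyperbolic groups, cocompactly cubulated groups, mapping class groups, and all hierarchically hyperbolic groups~\cite{BHS}. Bowditch proved that their asymptotic cones are bi-Lipschitz to CAT(0) spaces~\cite{Bo16,Bo18}, but his metric is constructed inside the cone and does not come from the group. Durham, Minsky, and Sisto~\cite[Theorem~A]{DMS} constructed asymptotically CAT(0) metrics on \emph{colorable} hierarchically hyperbolic groups, answering a question of Casals-Ruiz, Hagen, and Kazachkov~\cite{CRHK}. Their proof rests on stable cubical approximations of finite sets, and uses both the hierarchy and the coloring. Colorings do not always exist~\cite{Ha}. We show that neither structure is needed.

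\begin{theorem}\label{intro}
Every coarse median group $G$ of finite rank has a left-invariant asymptotically CAT(0) metric that is bi-Lipschitz equivalent to a word metric. At all large scales, the Vietoris--Rips complex of this metric is a finite universal space for proper actions of~$G$.
\end{theorem}

The first assertion is a special case of Theorem~\ref{main}, which concerns coarse median spaces and assumes neither local finiteness nor cocompactness. In particular, it covers all hierarchically hyperbolic spaces. As far as we know, it is new even without a group action. The second assertion is Theorem~\ref{rips}.

There is one respect in which we obtain less than~\cite{DMS}. Their metrics are roughly geodesic, whereas we only produce midpoints of pairs at distance $D$ with an error of order~$\sqrt D$. Kar's definition of an asymptotically CAT(0) \emph{group} asks for a geodesic space, and we do not claim to provide one. We do obtain, for each $\varepsilon>0$, a weighted Cayley graph whose cones are all $(1+\varepsilon)$-bi-Lipschitz to CAT(0) spaces; see Corollary~\ref{cayley}.

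For the Vietoris--Rips complexes we use the method of Varisco and Zaremsky~\cite{VZ}, which builds on~\cite{Za}. They compare finite subsets by two quantities in lexicographic order, and observe that adjoining midpoints improves the second without changing the first. In Section~\ref{MEDIAN} a loosely analogous argument, with the $\ell^1$ and $\ell^2$ metrics of a finite median algebra as the two quantities, gives a criterion for a space to be CAT(0). In Section~\ref{RIPS} we apply their Morse theory as it stands. In between we construct the metric. Section~\ref{WALLS} associates a poset of walls to each pair of points, and Section~\ref{ENERGY} measures this poset by the least energy needed to cross its walls in unit time. Only long chains of walls carry energy, so the bounded errors of a coarse median are never seen.

\medskip

It remains to define the groups in question. Median algebras and their rank are reviewed in the next section.

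\begin{definition}[coarse median spaces and groups]\label{cm}
Let $X$ be the vertex set of a connected graph, with its path metric~$d$. A \emph{coarse median of rank at most $\nu$} is a Lipschitz map $\mu\colon X^3\to X$ for which there is a function $h$ with the following property. For every finite $A\subseteq X$ there are a finite median algebra $\Pi$ of rank at most $\nu$ and a map $\lambda\colon\Pi\to X$ such that $A$ lies within $h(|A|)$ of $\lambda(\Pi)$, and
\[
d\bigl(\lambda\mu(a,b,c),\mu(\lambda a,\lambda b,\lambda c)\bigr)\le h(|A|)\qquad\text{for all }a,b,c\in\Pi.
\]
If $G$ acts on $X$ by isometries, then $\mu$ is \emph{coarsely equivariant} if the distance from $g\mu(a,b,c)$ to $\mu(ga,gb,gc)$ is bounded independently of $g,a,b,c$. A \emph{coarse median group of finite rank} is a finitely generated group with a coarsely equivariant coarse median of finite rank on its Cayley graph.
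\end{definition}

Equivariance is part of the definition here, as in~\cite{Fi} but not in~\cite{Bo13}. Working with graphs is no restriction, since a quasigeodesic space is equivariantly quasi-isometric to the graph obtained by joining nearby points.

\section{Median algebras and CAT(0) geometry}\label{MEDIAN}

The goal of this section is the following criterion. Along the way we prove three lemmas that will be applied to asymptotic cones in Section~\ref{WALLS}.

\begin{proposition}\label{criterion}
Let $(M,e)$ be a geodesic metric space that is also a median algebra of finite rank. Assume that:
\begin{enumerate}
\item the median is $1$-Lipschitz in each variable;
\item $e(x,y)^2\ge e(x,z)^2+e(z,y)^2$ whenever $z\in[x,y]$;
\item equality holds in \textup{(ii)} whenever $z$ has a complement in the lattice $[x,y]$.
\end{enumerate}
Then $M$ is CAT(0).
\end{proposition}

We first recall some standard facts; see~\cite{Ro,Bo13}. A \emph{median algebra} is a set $M$ with a ternary operation $\mu$ that embeds in some $\{0,1\}^I$ with the coordinatewise majority operation. Finite subsets generate finite subalgebras. The \emph{gate map} $\mu(x,y,-)$ is a homomorphism and retracts $M$ onto the \emph{interval} $[x,y]$. This interval is a distributive lattice with bottom $x$ and top $y$, where $u\wedge v=\mu(x,u,v)$ and $u\vee v=\mu(y,u,v)$. A \emph{monotone sequence} from $x$ to $y$ is a sequence $x=y_0\le\dots\le y_N=y$ in this lattice.

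A subset is \emph{convex} if it contains the interval between any two of its points. Finitely many pairwise intersecting convex sets have a common point. A \emph{wall} is a partition of $M$ into two nonempty convex sets, called \emph{halfspaces}. Any two distinct points are separated by a wall. Two walls \emph{cross} if all four intersections of their halfspaces are nonempty, and the \emph{rank} of $M$ is the supremum of the sizes of families of pairwise crossing walls.

In the next three lemmas, $(M,d)$ is a geodesic space and a median algebra of rank at most $\nu$, and the median is $k$-Lipschitz in each variable. The first and third are variants of observations of Bowditch~\cite{Bo14,Bo16}.

\begin{lemma}\label{monotone}
Let $x,y\in M$. For each $T\ge1$ there is a monotone sequence from $x$ to $y$ with $T$ steps, each of length at most $k^2d(x,y)/T$. Every monotone sequence from $x$ to $y$ has total length at most $\nu k^3d(x,y)$.
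\end{lemma}

\begin{proof}
Put $D=d(x,y)$. Let $p_0,\dots,p_T$ be the gates in $[x,y]$ of equally spaced points on a geodesic from $x$ to $y$, and let $q_t=p_0\vee\dots\vee p_t$. Since $q_{t-1}=q_{t-1}\vee p_{t-1}$ and $q_t=q_{t-1}\vee p_t$, we have $d(q_{t-1},q_t)\le k^2D/T$.

Now let $y_0,\dots,y_N$ be monotone from $x$ to $y$, and let $g_m$ be the gate map to $[y_{m-1},y_m]$. The numbers $a_{m,t}=d(g_mq_{t-1},g_mq_t)$ are at most $k^3D/T$, and $\sum_t a_{m,t}\ge d(y_{m-1},y_m)$. If $a_{m,t}>0$, then some wall separates $y_{m-1}$ from $y_m$ and also $q_{t-1}$ from $q_t$. If $m<m'$ and $t>t'$, then such walls for $(m,t)$ and $(m',t')$ cross, as the points $x,y,y_m,q_{t'}$ show. So for each value of $m+t$ at most $\nu$ of the $a_{m,t}$ are nonzero, and the total length is at most $\nu(N+T)k^3D/T$. Let $T\to\infty$.
\end{proof}

\begin{lemma}\label{helly}
Let $\mathcal C$ be a family of pairwise intersecting nonempty convex subsets of $M$, one of which is bounded. For every $\varepsilon>0$, some point lies within $3\varepsilon$ of all of them.
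\end{lemma}

\begin{proof}
Fix $x\in M$, and let $\ell(z)$ be the supremum of the lengths of monotone sequences from $x$ to $z$. Then $\ell(z)\ge\ell(u)+d(u,z)$ for $u\in[x,z]$. For a finite subfamily $F$ containing the bounded set, let $\ell_F$ be the infimum of $\ell$ on $C_F=\bigcap F\ne\emptyset$. These numbers are bounded by Lemma~\ref{monotone}. Choose $F$ with $\ell_F$ within $\varepsilon$ of their supremum, and $y\in C_F$ with $\ell(y)\le\ell_F+\varepsilon$.

Given $C\in\mathcal C$, there is $z\in C_F\cap C$ with $\ell(z)\le\ell_F+2\varepsilon$. The point $u=\mu(x,y,z)$ lies in $C_F\cap[x,y]\cap[x,z]$. Hence $d(u,y)\le\varepsilon$ and $d(u,z)\le2\varepsilon$.
\end{proof}

\begin{lemma}\label{linear}
If $x\ne y$, there are $a<b$ in $[x,y]$ such that $[a,b]$ is totally ordered and infinite.
\end{lemma}

\begin{proof}
Choose $a<b$ minimizing the largest number of pairwise crossing walls that separate $a$ from~$b$. Suppose $u,v\in[a,b]$ are incomparable. Every wall separating $u\wedge v$ from $u$ crosses every wall separating $u\wedge v$ from $v$, as the points $a,b,u,v$ show. So the pair $u\wedge v<u$ contradicts minimality. Finally, $[a,b]$ is connected, being a retract of $M$, and hence is infinite.
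\end{proof}

We can now prove the criterion. Approximation by the cube complexes of finite subalgebras is taken from~\cite{Bo16}. The issue here is to show that these approximations recover the given metric.

\begin{proof}[Proof of Proposition~\ref{criterion}]
Call two ordered pairs of points \emph{parallel} if the same halfspaces contain the second point but not the first. Gate maps send parallel pairs to each other, so by (i) they have the same length.

A finite subalgebra $\Pi\subseteq M$ is the vertex set of a CAT(0) cube complex~\cite{Ch,Ro}. The edges dual to a wall $W$ of $\Pi$ are parallel in $M$; let $|W|$ be their common length. Making every cube a euclidean box with these side lengths gives a CAT(0) metric $e_\Pi$, by Gromov's link condition~\cite[Chapter~II.5]{BH}. For $x,y\in\Pi$, let $\ell_\Pi(x,y)$ be the sum of $|W|$ over the walls of $\Pi$ separating $x$ from $y$.

Fix $x,y\in\Pi$. For a wall $W$ separating them, let $W^+$ be the side containing $y$, and write $V<W$ if $V^+\supsetneq W^+$. The subcomplex spanned by $\Pi\cap[x,y]$ is convex, and it can be identified with
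\[
\Bigl\{f\in\prod_W[0,|W|]\ \Big|\ f(V)=|V|\text{ whenever }V<W\text{ and }f(W)>0\Bigr\};
\]
compare~\cite{AOS}. Every coordinate is nondecreasing along the geodesic from $x$ to $y$.

\smallskip
\emph{Step 1: $e(x,y)\le e_\Pi(x,y)$.}
Let $a_W$ be the least element of $W^+\cap[x,y]$, and let $a_W^-$ be its neighbor across $W$. Applying a gate map to a geodesic, we find a geodesic $\gamma_W\colon[0,|W|]\to[a_W^-,a_W]$ of $M$ from $a_W^-$ to $a_W$. Define
\[
\Phi(f)=\bigvee_{f(W)>0}\gamma_W(f(W))\in[x,y],
\]
where the empty join is $x$. This map fixes $x$ and $y$.

Let $H$ be a halfspace of $M$ containing $y$ but not $x$, and write $H\cap\Pi=W^+$. If a term indexed by $V\ne W$ lies in $H$, then $a_V\in W^+$, so $W<V$ and $f(W)=|W|$. Therefore $\Phi(f)\in H$ if and only if $\gamma_W(f(W))\in H$.

Now let $f,f'$ lie in one cube. If they differ only in the coordinate $W$, then $(\Phi f,\Phi f')$ is parallel to $(\gamma_W(f(W)),\gamma_W(f'(W)))$. If they differ in several coordinates, split these into two groups. The two points obtained by mixing $f$ and $f'$ accordingly have complementary images in $[\Phi f,\Phi f']$. By (iii) and induction, $\Phi$ is isometric on each cube. So $\Phi$ is $1$-Lipschitz.

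\smallskip
\emph{Step 2: if $\Pi\subseteq\Pi'$, then $\Delta=\ell_{\Pi'}(x,y)-\ell_\Pi(x,y)$ is nonnegative, and $e_{\Pi'}(x,y)\le e_\Pi(x,y)+\Delta$.}
Each wall of $\Pi'$ separating $x$ from $y$ restricts to a wall $W$ of $\Pi$. Let $|W|'$ be the total length of the walls restricting to $W$. Then $|W|'\ge|W|$ by the triangle inequality, and $\Delta=\sum_W(|W|'-|W|)$.

Take the $e_\Pi$-geodesic from $x$ to $y$ and stretch each coordinate $W$ by the factor $|W|'/|W|$. As the coordinates are monotone, the length grows by at most $\Delta$. Now let the motion in the coordinate $W$ run through the walls restricting to $W$, one at a time and in an order compatible with~$<$. The result is a path of the same length in the complex of $\Pi'$.

\smallskip
\emph{Step 3: for each $\varepsilon>0$ there is $\Pi'\supseteq\Pi$ with $e_{\Pi'}(x,y)\le e(x,y)+\varepsilon$.}
Put $D=e(x,y)$. Let $x_0,\dots,x_n$ be a monotone edge path in $\Pi$ from $x$ to $y$. By Lemma~\ref{monotone} there is a monotone sequence $y_0,\dots,y_N$ from $x$ to $y$ with steps of length at most $D/N$. Let $\Pi'$ be generated by $\Pi$ and the $y_j$.

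Give a wall of $\Pi'$ the label $(i,j)$ if it separates $x_{i-1}$ from $x_i$ and $y_{j-1}$ from $y_j$. Each wall separating $x$ from $y$ has exactly one label. The label determines how it partitions the generators, and so determines the wall. Its length is $e(p_{i-1,j},p_{i,j})$, where $p_{i,j}=\mu(y_{j-1},y_j,x_i)$. For fixed $j$ the $p_{i,j}$ form a monotone sequence from $y_{j-1}$ to $y_j$, so (ii) gives
\[
\sum_{i,j}e(p_{i-1,j},p_{i,j})^2\le\sum_je(y_{j-1},y_j)^2\le D^2/N.
\]
The quantity $i+j$ is strictly increasing with respect to $<$. So there is a path from $x$ to $y$ which, for $s=2,\dots,n+N$ in turn, crosses all walls with $i+j=s$ along the diagonal of a box. By Cauchy--Schwarz its squared length is at most $(n+N)D^2/N$. Take $N$ large.

\smallskip
To finish, let $A\subseteq M$ be finite and $\varepsilon>0$. By Lemma~\ref{monotone}, the sum $\sum_{x,y\in A}\ell_\Pi(x,y)$ is bounded independently of $\Pi\supseteq A$. Choose $\Pi$ bringing it within $\varepsilon$ of its supremum. By Step~2, from then on enlarging the subalgebra increases no distance between points of $A$ by more than $\varepsilon$. Apply Step~3 to each pair in $A$ in turn. By Step~1, the final subalgebra $\Pi'$ satisfies $e\le e_{\Pi'}\le e+2\varepsilon$ on $A$.

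Thus $A$ embeds isometrically in an ultralimit of CAT(0) spaces, which is CAT(0). Taking for $A$ the vertices of a geodesic triangle and two points on its sides gives the CAT(0) inequality in~$M$.
\end{proof}

\section{Walls in coarse median spaces}\label{WALLS}

For the next two sections, fix $(X,d)$ as in Definition~\ref{cm}, an isometric action of a group $G$, and a coarsely equivariant coarse median $\mu$ of rank at most $\nu$, where $\nu\ge2$. Let $\cH$ be the set of nonempty proper subsets of $X$. The \emph{height} of a poset is the supremum of the cardinalities of its chains.

\begin{proposition}\label{model}
There are a $G$-invariant partial order on $\cH$ and a $G$-invariant set $Y$ of down-sets of $\cH$ with the following properties. For $u,v\in Y$, write $\cP(u,v)$ for the poset $v\setminus u$ and $\sigma(u,v)$ for its height.
\begin{enumerate}
\item $Y$ is a median algebra under the majority operation, and it contains $u_x=\{P\in\cH\mid x\in P\}$ for each $x\in X$.
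\item $\cP(v,u)$ is isomorphic to the opposite of $\cP(u,v)$, and $z\mapsto z\setminus u$ is a bijection from $[u,v]$ to the set of down-sets of $\cP(u,v)$.
\item $\sigma$ is a metric, and $x\mapsto u_x$ is a quasi-isometry $(X,d)\to(Y,\sigma)$ that preserves medians up to bounded error.
\item There is $c$ such that no $\cP(u,v)$ contains $\nu+1$ chains of cardinality $c$ whose elements are incomparable whenever they come from different chains.
\end{enumerate}
\end{proposition}

Nothing else from this section is used later. The space $Y$ is a dual of Sageev's type with a chain metric. Such duals were constructed by Petyt and Zalloum~\cite{PZ} when hulls of finite sets are quasi-isometric to cube complexes. We replace that hypothesis by two arguments in asymptotic cones.

After a bounded change we may assume that $\mu$ is symmetric and $\mu(a,a,b)=a$~\cite{Bo13}. It is $k$-Lipschitz in each variable for some $k$. By~\cite[Theorem~2.3]{Bo13}, it induces a median of rank at most $\nu$ on every asymptotic cone of $X$, so Lemmas~\ref{helly} and~\ref{linear} apply there. We also use the following \emph{transfer principle}, which follows from Definition~\ref{cm} by induction on expressions. Consider finitely many equations between iterated medians. If every tuple in every median algebra of rank at most $\nu$ satisfies one of them, then every tuple in $X$ satisfies one of them up to a uniformly bounded error.

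As in~\cite{SW}, put $\langle a_1;w\rangle=a_1$ and $\langle a_1,\dots,a_{n+1};w\rangle=\mu(\langle a_1,\dots,a_n;w\rangle,a_{n+1},w)$. In a median algebra this point lies in every convex set containing all the $a_i$. A halfspace containing $w$ contains it if and only if it contains some~$a_i$.

\begin{lemma}\label{breadth}
In a median algebra of rank at most $\nu$, if $n>\nu$ then some $a_i$ can be deleted from $\langle a_1,\dots,a_n;w\rangle$ without changing its value.
\end{lemma}

\begin{proof}
Otherwise, for each $i$ some halfspace contains $w$ and $a_i$ but no other $a_j$. Since $n\ge3$, the corresponding $n$ walls cross pairwise.
\end{proof}

For $P\subseteq X$, define the \emph{hull}
\[
\overline P=\{\,g\langle g^{-1}a_1,\dots,g^{-1}a_\nu;g^{-1}w\rangle\mid a_i\in P,\ w\in X,\ g\in G\,\}.
\]
Then $P\subseteq\overline P$ and $\overline{gP}=g\overline P$. Each displayed point is uniformly close to $\langle a_1,\dots,a_\nu;w\rangle$. Call $C\subseteq X$ \emph{$r$-convex} if $\mu(p,p',w)$ lies within $r$ of $C$ for all $p,p'\in C$ and $w\in X$. The next lemma is essentially due to Bowditch~\cite{BoH}.

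\begin{lemma}\label{hull}
There is $r$ such that every hull is $r$-convex.
\end{lemma}

\begin{proof}
In a median algebra of rank at most $\nu$, let $z=\mu(\langle\mathbf a;w\rangle,\langle\mathbf b;w'\rangle,w'')$, where $\mathbf a$ and $\mathbf b$ are $\nu$-tuples. Every halfspace containing $z$ contains an entry of $\mathbf a$ or $\mathbf b$, so $z=\langle\mathbf a,\mathbf b;z\rangle$. By Lemma~\ref{breadth}, $z=\langle\mathbf c;z\rangle$ for some $\nu$-tuple $\mathbf c$ of these entries. Apply the transfer principle.
\end{proof}

For hierarchically hyperbolic spaces, a Helly property like the following one was proved in~\cite{HHP}.

\begin{lemma}\label{coarsehelly}
There is $\delta\ge1$ with the following property. If a family of nonempty hulls has pairwise distances at most $1$, and all its members meet one bounded set, then some point lies within $\delta$ of all of them.
\end{lemma}

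\begin{proof}
Otherwise there are such families $\mathcal C_i$ for which $R_i=\min_x\sup_{C\in\mathcal C_i}d(x,C)$ is finite and tends to infinity. Let $x_i$ attain the minimum. Add to $\mathcal C_i$ the hull of the closed ball $B(x_i,R_i)$. It meets all other members, and it has diameter $O(R_i)$ because $\langle x_i,\dots,x_i;w\rangle=x_i$. In the cone with base points $x_i$ and scales $R_i$, each sequence $C_i\in\mathcal C_i$ has a nonempty limit, which is convex by Lemma~\ref{hull}.

Any two of these limits meet. Indeed, given $C,C'\in\mathcal C_i$, choose $q\in C$ and $q'\in C'$ in $B(x_i,R_i)$, and choose $p\in C$ and $p'\in C'$ with $d(p,p')\le1$. Then $\mu(q,q',p)$ lies within $r$ of $C$, within $r+k$ of $C'$, and within $2kR_i$ of $q$.

By Lemma~\ref{helly}, some point $(y_i)$ of the cone lies within $1/2$ of all the limits. But we can choose $C_i\in\mathcal C_i$ with $d(y_i,C_i)\ge R_i$, a contradiction.
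\end{proof}

Write $P^*=X\setminus P$, and define the order on $\cH$ by
\[
P<Q\iff d(\overline{P^*},\overline Q)\ge2.
\]
If $P<Q$, then the $1$-neighborhood of $\overline Q$ misses $\overline{P^*}$ and so lies in $P$. Hence $<$ is transitive, and it is irreflexive because $X$ is connected. The same remark gives
\begin{equation}\label{chain}
d(\overline{P_1^*},\overline{P_n})\ge n\qquad\text{whenever }P_1<\dots<P_n\text{ and }n\ge2.
\end{equation}

\begin{lemma}\label{separate}
For each $n$ there is $D$ such that, whenever $d(x,y)\ge D$, there are $P<Q$ in $\cH$ with $d(x,\overline P)>n$ and $d(y,\overline{Q^*})>n$.
\end{lemma}

\begin{proof}
Suppose $x_i,y_i$ are counterexamples with $R_i=d(x_i,y_i)\to\infty$. They define points $x\ne y$ in the cone with base points $x_i$ and scales $R_i$. Take $a=(a_i)$ and $b=(b_i)$ as in Lemma~\ref{linear}, and put $g_i=\mu(a_i,b_i,-)$. For \emph{any} sequence $w_i\in X$ we have $d(g_iw_i,a_i)\le k\,d(a_i,b_i)$. So $(g_iw_i)$ is a point of the cone, and it lies in $[a,b]$ by the transfer principle. Call it the \emph{shadow} of $(w_i)$. Sequences at bounded distance have the same shadow, and the shadows of $(x_i)$ and $(y_i)$ are $a$ and~$b$.

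For $t=(t_i)\in[a,b]$, let
\[
P_i(t)=\bigl\{w\in X\bigm| d(g_iw,\mu(b_i,t_i,g_iw))<d(g_iw,\mu(a_i,t_i,g_iw))\bigr\}.
\]
The shadow $p$ of a sequence in $P_i(t)$ satisfies $d(p,p\vee t)\le d(p,p\wedge t)$. Since $[a,b]$ is totally ordered, this forces $p\in[t,b]$. Likewise, sequences in $P_i(t)^*$ have shadows in $[a,t]$. The same holds for the hulls of these sets, because $[t,b]$ and $[a,t]$ are convex and $g_i$ preserves medians up to uniformly bounded error.

Choose $a<t<t'<b$. Comparing shadows shows that, for almost all $i$ with respect to the ultrafilter, $P=P_i(t)$ and $Q=P_i(t')$ contain $y_i$ but not $x_i$ and have the required properties. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
Let $Y$ consist of those $u\subseteq\cH$ that contain exactly one of $P$ and $P^*$ for each $P\in\cH$, and for which $\{\overline P\mid P\in u\}$ satisfies the hypotheses of Lemma~\ref{coarsehelly}. Such a $u$ is a down-set: if $P<Q$ and $Q\in u$, then $P^*\notin u$.

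(i) Clearly $u_x\in Y$. Any two members of the majority of $u,v,w$ lie together in one of $u,v,w$, so the majority is in $Y$.

(ii) The map $P\mapsto P^*$ reverses the order and sends $\cP(u,v)$ to $\cP(v,u)$. A point $z\in[u,v]$ is determined by the down-set $z\setminus u$. Conversely, let $\cD$ be a down-set of $\cP(u,v)$, and obtain $z$ from $u$ by replacing $Q^*$ with $Q$ for each $Q\in\cD$. If two members of $z$ lie together neither in $u$ nor in $v$, then they are $Q$ and $P^*$ with $Q\in\cD$ and $P\in\cP(u,v)\setminus\cD$. Since $P\not<Q$, their hulls are at distance at most $1$. So $z\in Y$.

(iii) The triangle inequality holds because $\cP(u,w)\subseteq\cP(u,v)\cup\cP(v,w)$. Call $x\in X$ an \emph{$n$-root} of $u$ if $d(x,\overline P)\le n$ for all $P\in u$. By Lemma~\ref{coarsehelly} we can choose a $\delta$-root $\pi u$ of each $u$, and \eqref{chain} gives $\sigma(u,v)\le d(\pi u,\pi v)+2\delta$.

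Let $x$ and $y$ be $n$-roots of $u$ and $v$ with $d(x,y)\ge D(n)$. The sets $P<Q$ of Lemma~\ref{separate} satisfy $P\notin u$ and $Q\in v$, so both lie in $\cP(u,v)$. Thus
\begin{equation}\label{roots}
\text{if }\sigma(u,v)\le1\text{, then $n$-roots of $u$ and $v$ are at distance less than }D(n).
\end{equation}
Filtering $\cP(u,v)$ by height and using (ii), we can join $u$ to $v$ by $\sigma(u,v)$ steps of length $1$. Hence $d(\pi u,\pi v)\le D(\delta)\sigma(u,v)$. Moreover, $x$ is a $0$-root of $u_x$, and $\mu(\pi u,\pi v,\pi w)$ is an $(r+2k\delta)$-root of the median of $u,v,w$. By \eqref{roots}, $\pi$ is a quasi-inverse of $x\mapsto u_x$ and preserves medians up to bounded error.

(iv) Given such chains, let $z_0,\dots,z_\nu\in[u,v]$ correspond to the down-sets they generate. Then $\langle z_0,\dots,z_\nu;v\rangle$ corresponds to the union of these down-sets. Deleting $z_s$ removes the whole $s$-th chain, and so moves this point by at least $c$. By Lemma~\ref{breadth}, the transfer principle, and (iii), for some $s$ it moves by a uniformly bounded amount. Take $c$ larger than this bound.
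\end{proof}

\section{The energy of a poset}\label{ENERGY}

The algebra $Y$ can have infinite rank, so we cannot simply make its cubes euclidean. Instead we look for a notion of length that ignores short chains. Fix $c$ as in Proposition~\ref{model}(iv), and call a poset \emph{thin} if it has finite height and has the property stated there. Subposets of thin posets are thin.

\begin{proposition}\label{length}
There are an integer $b$ and an isomorphism invariant $L(\cP)\ge0$ of thin posets with the following properties, where $T$ denotes the height of $\cP$.
\begin{enumerate}
\item $L$ is unchanged by reversing the order, and does not increase on passing to a subposet.
\item $\lfloor T/b\rfloor\le L(\cP)\le\sqrt\nu\,T$.
\item If $\cD$ is a down-set, then $L(\cP)^2\ge L(\cD)^2+L(\cP\setminus\cD)^2$, with equality if $\cP\setminus\cD$ is also a down-set.
\item If $\cP=\cP_1\sqcup\dots\sqcup\cP_n$, each $\cP_1\cup\dots\cup\cP_i$ is a down-set, and $\cP_i$ has height $T_i$, then $L(\cP)\le\sum_i\bigl(L(\cP_i)+\nu\sqrt{T_i}\bigr)$.
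\item There is a down-set $\cD$ such that $L(\cD)$ and $L(\cP\setminus\cD)$ are both at most $\frac12L(\cP)+2\nu\sqrt T+1$.
\end{enumerate}
\end{proposition}

The definition is modeled on F.~Riesz's description of $\int|f'|^2$ as the supremum of the sums $\sum|\Delta f|^2/\Delta t$.

\begin{definition}[packings \& energy]
Put $b=(\nu+1)c+1$. A \emph{block} in $\cP$ is a chain of cardinality $b$. A \emph{packing} is a finite, possibly empty, sequence of blocks $\beta_1,\dots,\beta_N$ such that, for $i<j$, no element of $\beta_j$ is less than or equal to an element of $\beta_i$. A \emph{schedule} of duration $S>0$ is a weakly order-preserving map $\tau$ from $\cP$ to an interval of length $S$. Its \emph{energy} is
\[
\cE(\tau)=\sup_{\text{packings}}\ \sum_{i=1}^N\frac1{\tau(\max\beta_i)-\tau(\min\beta_i)}\in[0,\infty].
\]
Let $L(\cP)^2$ be the infimum of the energies of schedules of duration~$1$.
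\end{definition}

Stretching time by a factor divides the energy by that factor. This has two consequences. Every schedule of duration $S$ satisfies
\begin{equation}\label{amgm}
L(\cP)\le\sqrt{S\,\cE(\tau)}\le\tfrac12\bigl(S+\cE(\tau)\bigr),
\end{equation}
and for each $S>L(\cP)$ there is a schedule of duration $S$ and energy at most $S$.

Thinness enters only through the next lemma. Its proof is a deletion argument of a kind familiar from the theory of forbidden submatrices; compare~\cite{FH}.

\begin{lemma}\label{packing}
A packing in a thin poset of height $T$ has at most $\nu T$ blocks.
\end{lemma}

\begin{proof}
Let $\hgt(p)\in\{1,\dots,T\}$ be the largest cardinality of a chain with top $p$. Suppose $\beta_1,\dots,\beta_N$ is a packing with $N>\nu T$. In an array with $N$ rows and $T$ columns, mark the cell $(i,\hgt(p))$ for the elements $p$ in positions $1,c+1,\dots,(\nu+1)c+1$ of $\beta_i$. There are $(\nu+2)N$ marks.

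Alternate the following two operations, starting and ending with the first and performing it $\nu+1$ times. The first deletes from each row its mark with the smallest column index. The second deletes from each column its mark with the largest row index. At most $(\nu+1)N+\nu T$ marks are deleted, so some mark $(i_0,t_0)$ survives. Running through the deletions backwards, we find rows $i_0<\dots<i_\nu$ and columns $t_0>\dots>t_{\nu+1}$ such that all cells $(i_s,t_s)$ and $(i_s,t_{s+1})$ were marked.

The elements of $\beta_{i_s}$ with heights in $[t_{s+1},t_s]$ form a chain with more than $c$ elements. Let $p$ and $p'$ belong to the chains for $s<s'$. Then $p'\not\le p$ by the definition of a packing, and $p\not<p'$ because $\hgt(p)\ge\hgt(p')$. This contradicts thinness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{length}]
(i) Schedules and packings can be reversed. Schedules restrict to subposets, and a packing in a subposet is a packing in $\cP$.

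(ii) A longest chain contains a packing of $N=\lfloor T/b\rfloor$ consecutive blocks. For a schedule of duration $1$ their time spans sum to at most $1$, so the energy is at least $N^2$. For $T>0$ the schedule $\hgt/T$ has energy at most $\nu T^2$, by Lemma~\ref{packing}.

(iii) A packing in $\cD$ followed by a packing in $\cP\setminus\cD$ is a packing. Hence every schedule satisfies
\begin{equation}\label{super}
\cE(\tau)\ge\cE(\tau|_{\cD})+\cE(\tau|_{\cP\setminus\cD}),
\end{equation}
which gives the inequality. If both parts are down-sets, then no element of one is comparable to an element of the other. So any schedules of the parts in $[0,1]$ combine to a schedule of $\cP$. Each block lies in one part, and equality holds in \eqref{super}.

(iv) We may assume that all $\cP_i$ are nonempty. For $S_i>L(\cP_i)$, choose a schedule of $\cP_i$ of duration $S_i$ and energy at most $S_i$. Add idle time $\sqrt{T_i}$ before and after it, and concatenate. This gives a schedule of $\cP$ of duration $\sum_i(S_i+2\sqrt{T_i})$.

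Consider a packing. Its blocks contained in $\cP_i$ contribute at most $S_i$ to the energy. If a block meets several parts, define its \emph{size} to be the largest $T_i$ among these parts. A block of size $s$ spans an idle period of length $\sqrt s$, and so contributes at most $s^{-1/2}$. The blocks of size at most $s$ lie in the union of the parts with $T_i\le s$, so by Lemma~\ref{packing} there are at most $\nu\sum_{T_i\le s}T_i$ of them. Summing by parts, the blocks meeting several parts contribute at most
\[
\sum_{s\ge1}\bigl(s^{-1/2}-(s+1)^{-1/2}\bigr)\,\nu\sum_{T_i\le s}T_i=\nu\sum_i\sqrt{T_i}.
\]
Now apply \eqref{amgm}, use $1+\nu/2\le\nu$, and let $S_i\to L(\cP_i)$.

(v) Put $S=L(\cP)+1$, and let $\tau\colon\cP\to[0,S]$ be a schedule of energy at most $S$. Put $\cD_t=\tau^{-1}[0,t)$ and $\varphi(t)=\frac12\bigl(t+\cE(\tau|_{\cD_t})\bigr)$. The function $\varphi$ is increasing, and it is left continuous because packings are finite. So there is a largest $t\in[0,S]$ with $\varphi(t)\le S/2$, and then $L(\cD_t)\le S/2$ by \eqref{amgm}.

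For $t<t'\le S$, inequality \eqref{super} gives
\[
\tfrac12\bigl(S-t'+\cE(\tau|_{\cP\setminus\cD_{t'}})\bigr)\le S-\varphi(t')<S/2.
\]
Letting $t'$ decrease to $t$, and again using that packings are finite, we get $L(\tau^{-1}(t,S])\le S/2$. This also holds if $t=S$, when the poset is empty. Finally, $\tau^{-1}(t)$ contains no block, since the energy is finite, so $L(\tau^{-1}(t))=0$. By (iv), $L(\cP\setminus\cD_t)\le S/2+2\nu\sqrt T$.
\end{proof}

All the ingredients of the main result are now in place.

\begin{theorem}\label{main}
Let $(X,d)$ be the vertex set of a connected graph, with an isometric action of a group $G$ and a coarsely equivariant coarse median of finite rank. Then there is a $G$-invariant metric $e$ on $X$, bi-Lipschitz equivalent to $d$, all of whose asymptotic cones are CAT(0). Moreover, there is $C$ such that for all $x,y\in X$ some $z\in X$ satisfies
\begin{equation}\label{mid}
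\max\{e(x,z),e(z,y)\}\le\tfrac12e(x,y)+C\sqrt{e(x,y)}.
\end{equation}
\end{theorem}

\begin{proof}
For $u,v\in Y$ write $L(u,v)=L(\cP(u,v))$, and define
\[
e(u,v)=\inf\sum_{i=1}^n\Bigl(L(u_{i-1},u_i)+\nu\sqrt{\sigma(u_{i-1},u_i)}\Bigr),
\]
where the infimum is over all sequences $u=u_0,\dots,u_n=v$ in $Y$. This is a $G$-invariant metric in which distinct points are at distance at least $\nu$.

Given such a sequence, let $\cP_i$ consist of those $P\in\cP(u,v)$ for which $i$ is the first index with $P\in u_i$. Then $\cP_i\subseteq\cP(u_{i-1},u_i)$, and each $\cP_1\cup\dots\cup\cP_i$ is a down-set of $\cP(u,v)$. So Proposition~\ref{length}(i) and (iv) give
\begin{equation}\label{compare}
L\le e\le L+\nu\sqrt\sigma.
\end{equation}
By Proposition~\ref{length}(ii), $e$ is quasi-isometric to $\sigma$. Put $e(x,y)=e(u_x,u_y)$. This metric on $X$ is quasi-isometric to $d$, and hence bi-Lipschitz to it, since both are uniformly discrete. Inequality \eqref{mid} follows from Proposition~\ref{length}(v), Proposition~\ref{model}(ii), and the coarse density of $X$ in $Y$.

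Let $M$ be an asymptotic cone of $(X,e)$, or equivalently of $(Y,e)$. It is complete, and it has midpoints by \eqref{mid}, so it is geodesic. By \eqref{compare}, its metric is the limit of the rescaled functions $L$. By Proposition~\ref{model}(iii), the medians of $X$ and $Y$ induce the same operation on $M$, which is a median of rank at most $\nu$. We check the three conditions of Proposition~\ref{criterion}.

(i) For $a,a',u,v\in Y$ we have $\cP(\mu(a,a',u),\mu(a,a',v))\subseteq\cP(u,v)$. Apply Proposition~\ref{length}(i).

(ii) Let $z\in[x,y]$, and choose representatives $x_i,y_i,z_i\in Y$. Replacing $z_i$ by $\mu(x_i,y_i,z_i)$, we may assume that $z_i\in[x_i,y_i]$. Then $\cP(x_i,z_i)$ is a down-set of $\cP(x_i,y_i)$ with complement $\cP(z_i,y_i)$. Apply Proposition~\ref{length}(iii).

(iii) Let $z'$ be a complement of $z$, represented by $z_i'\in[x_i,y_i]$. Replacing $x_i$ and $y_i$ by $z_i\wedge z_i'$ and $z_i\vee z_i'$ does not change $x$ or $y$. Now $\cP(z_i,y_i)=\cP(x_i,z_i')$ is a down-set too, so we are in the equality case of Proposition~\ref{length}(iii).

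Therefore $M$ is CAT(0).
\end{proof}

\begin{corollary}\label{cayley}
Let $G$ be a coarse median group of finite rank, and let $\varepsilon>0$. Then $G$ has a finite generating set with positive weights such that every asymptotic cone of the weighted Cayley graph is $(1+\varepsilon)$-bi-Lipschitz to a CAT(0) space.
\end{corollary}

\begin{proof}
For large $R$, use the generators $g\ne1$ with $e(1,g)\le R$, weighted by $e(1,g)$. The resulting metric satisfies $e_R\ge e$. Let $F_j$ be the supremum of $e_R/e$ over pairs with $0<e\le(3/2)^jR$. Then $F_0=1$, and \eqref{mid} gives
\[
F_{j+1}\le F_j\bigl(1+2C(2/3)^{j/2}R^{-1/2}\bigr).
\]
So $e_R\le(1+\varepsilon)e$ once $R$ is large enough.
\end{proof}

\section{Vietoris--Rips complexes}\label{RIPS}

We now apply the Morse theory of~\cite{VZ} to the metric $e$. For a metric space $Z$, the \emph{Vietoris--Rips complex} $\rips_t(Z)$ is the geometric realization of the poset of nonempty finite subsets of diameter at most $t$. A \emph{universal space for proper actions} $\underline EG$ is a $G$-CW complex with finite stabilizers in which every finite subgroup has a contractible fixed set. It is \emph{finite} if it has finitely many orbits of cells.

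The next statement combines Lemma~3.2 and Proposition~3.4 of~\cite{VZ}, where it is proved using the Morse function $S\mapsto(\diam S,-|S|)$.

\begin{proposition}[Varisco--Zaremsky]\label{link}
Let $G$ act properly and cocompactly by isometries on a nonempty metric space $Z$ with finite balls, and let $t>0$. Let $\zeta$ be a $G$-map from the set of nonempty finite subsets of $Z$ to itself. Suppose that whenever $D=\diam S>t$:
\begin{enumerate}
\item if $\zeta(S)\subseteq S$, then $\diam(S'\cup\zeta(S))<D$ for every $S'\subseteq S$ that is empty or has diameter less than $D$;
\item if $\zeta(S)\not\subseteq S$, then $\diam(S'\cup\zeta(S))=D$ for every $S'\supseteq S$ of diameter $D$.
\end{enumerate}
Then $\rips_t(Z)$ is a finite $\underline EG$.
\end{proposition}

In~\cite{VZ} the map $\zeta$ comes from midpoints of geodesics. The following adaptation needs only the midpoints in the cones.

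\begin{theorem}\label{rips}
In the setting of Theorem~\ref{main}, let $x_0\in X$, and suppose that $\{g\in G\mid d(x_0,gx_0)\le R\}$ is finite for every $R$. Then $\rips_t(Gx_0,e)$ is a finite $\underline EG$ for all sufficiently large $t$, provided that $Gx_0$ is coarsely dense in $X$.
\end{theorem}

\begin{proof}
The orbit $Z=Gx_0$ has finite balls and the same asymptotic cones as $X$. For $x,y\in Z$, let $\operatorname{Mid}(x,y)$ be the set of $m\in Z$ such that
\[
e(s,m)<e(x,y)\quad\text{for all }s\in Z\text{ with }e(s,x),\,e(s,y)\le e(x,y).
\]
This set is finite, as one sees by taking $s=x$, and it depends equivariantly on $(x,y)$.

We claim that it is nonempty when $e(x,y)$ is large. Otherwise, take pairs $x_i,y_i$ for which it is empty, with $e(x_i,y_i)\to\infty$. Rescale by these distances to get points $x,y$ at distance $1$ in a cone, and let $m=(m_i)$ be their midpoint. Points $s_i$ witnessing $m_i\notin\operatorname{Mid}(x_i,y_i)$ define a point $s$ with $e(s,x),e(s,y)\le1\le e(s,m)$. But the cone is CAT(0), so $e(s,m)\le\sqrt3/2$. This proves the claim.

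Let $t$ be so large that the claim holds whenever $e(x,y)>t$. If $D=\diam S>t$, let $\zeta(S)$ be the union of the sets $\operatorname{Mid}(x,y)$ over all $x,y\in S$ with $e(x,y)=D$. Otherwise put $\zeta(S)=S$. In the first case, if $S'\supseteq S$ has diameter $D$, then every point of $\zeta(S)$ is at distance less than $D$ from every point of $S'$. In particular, points of $\zeta(S)$ may be used as $s$ in the definition of each of these sets $\operatorname{Mid}(x,y)$, which gives $\diam\zeta(S)<D$. Both conditions of Proposition~\ref{link} follow.
\end{proof}

Theorem~\ref{intro} is the case $X=G$ of Theorems~\ref{main} and~\ref{rips}.

\begin{question}
Can the error $C\sqrt{e(x,y)}$ in \eqref{mid} be replaced by a constant? In our construction it comes from the blocks that meet several parts in Proposition~\ref{length}(iv). A roughly geodesic version of Theorem~\ref{main} would allow one to apply the boundary construction of~\cite{DMS} to all coarse median groups of finite rank.
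\end{question}

\begin{question}
Does every group that acts properly and coboundedly on an injective metric space have a left-invariant asymptotically CAT(0) metric quasi-isometric to a word metric? The cones of such a group need not be median~\cite{HHP,Hae}, so Proposition~\ref{criterion} would need a substitute.
\end{question}

\end{document}
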